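\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\hX}{\widehat X}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[The inverse resonance problem]{Uniqueness in the inverse resonance problem for surfaces with hyperbolic ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For surfaces with hyperbolic ends and at least three funnels, we show that the resonances of the Laplacian on a single flat line bundle determine the surface up to isometry. The bundle must satisfy an irrationality condition, which involves the metric only through the widths of the funnels. On a compact set the metric and the topology are arbitrary. As an application we show that the ordinary resonances determine every member of an infinite-dimensional class of smooth surfaces with a symmetry of order three, within that class.
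\end{abstract}

\maketitle

\section{Introduction}\label{intro.sec}

A \emph{surface with hyperbolic ends} is a smooth, complete, connected, oriented Riemannian surface $X$ which, outside a compact set, is a finite union of hyperbolic funnel ends and cusp ends. Let $L$ be a flat Hermitian line bundle on $X$, with holonomy character $\kappa:H_1(X,\bbZ)\to U(1)$, and let $\Delta$ be the positive Laplacian on sections of $L$. In physical terms, $\kappa$ is a system of Aharonov--Bohm fluxes. The \emph{resonances} of $(X,L)$ are the poles of the meromorphic continuation of $R(s)=(\Delta-s(1-s))^{-1}$, counted with multiplicity. The inverse resonance problem asks to what extent they determine $X$.

Let $\ell_1,\dots,\ell_{n_F}$ be the widths of the funnels, and let $e^{2\pi i\theta_j}$ be the monodromy of sections around the $j$th funnel. We call $(X,L)$ \emph{admissible} if $n_F\ge3$, the character $\kappa$ is injective, and
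\begin{equation}\label{adm}
\frac{|k+\theta_i|}{\ell_i}\ne\frac{|l+\theta_j|}{\ell_j}\qquad\text{for } i\ne j \text{ and } k,l\in\bbZ .
\end{equation}
When the widths are commensurable, (\ref{adm}) follows from the other two conditions.

\begin{theorem}\label{thm.main}
If two admissible pairs $(X,L)$ and $(X',L')$ have the same resonances, then there is an isometry $X\to X'$ which carries $L$ to $L'$ or to its complex conjugate.
\end{theorem}

There is no hypothesis of curvature, analyticity, symmetry or genericity on the compact part. The genus, the ends and the size of the non-hyperbolic region are not assumed to agree. Conjugate bundles always have the same resonances, so the remaining ambiguity cannot be removed. For given widths the inadmissible characters lie in countably many hypersurfaces, and thus one character serves for all perturbations at once:

\begin{corollary}\label{cor.main}
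Let $(X,g_0)$ be a surface with hyperbolic ends and at least three funnels. For almost every $\kappa$, and in particular for some $\kappa$ arbitrarily close to the trivial character, the following holds. Any two compactly supported perturbations of $g_0$ with the same $\kappa$-twisted resonances are isometric.
\end{corollary}

Without the twist, uniqueness fails for surfaces with hyperbolic ends, since Sunada's method produces isoresonant pairs \cite[Remark 2.15]{GZ:1997}, \cite{BD:2003}. The general positive results in the literature concern finiteness and compactness. Borthwick, Judge and Perry \cite{BJP:2005} used the Selberg zeta function to show that resonances determine a surface of constant curvature up to finitely many possibilities. In variable curvature they proved compactness of isoresonant sets for a class of conformal perturbations \cite{BJP:2003}. Borthwick and Perry \cite{BP:2011} extended this to all perturbations supported in a fixed compact set. The scattering theory of unitary twists on hyperbolic surfaces was developed by Doll, Fedosova and Pohl \cite{DFP:1,DFP:2}.

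Uniqueness is known if the whole Dirichlet-to-Neumann map or scattering operator is given \cite{LU:2001,SB:2005}. From resonances alone it has been obtained in one dimension \cite{Zw:2001,Ko:2004}, under rotational symmetry \cite{IK:2019}, and for certain symmetric analytic obstacles \cite{Ze:2004}; see the survey \cite{DH:2011}. We know of no earlier theorem in which the resonances of one operator determine an arbitrary smooth metric on a compact region of dimension greater than one.

The proof also applies to the ordinary Laplacian when a symmetry supplies the flux. Let $\mathcal S$ be the class of surfaces with hyperbolic ends such that:
\begin{enumerate}
\item there are no cusps, and there are at least three funnels, whose widths are pairwise incommensurable;
\item there is a fixed-point-free isometry of order three which preserves each funnel and has a quotient of genus zero.
\end{enumerate}
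The simplest members are tori with three funnels. The metric on the compact part of the quotient is arbitrary.

\begin{theorem}\label{thm.three}
Two surfaces in $\mathcal S$ whose Laplacians on functions have the same resonances are isometric.
\end{theorem}

We do not treat surfaces with one or two funnels. Nor do we settle whether untwisted isoresonant sets are always finite.

The proof has three steps. In \S\ref{model.sec} we realize the resonances as the zeros of a determinant in which $\cos\pi s$ enters as a coupling constant. In \S\ref{minors.sec} we use Carlson's theorem to uncouple this constant from $s$. The functional equation then produces a new coupling constant, and the process can be repeated indefinitely. In this way the resonances determine every principal minor of a scattering matrix, at every energy.

Second, by a theorem of Loewy \cite{Lo:1986}, principal minors determine a matrix up to diagonal similarity and transposition, unless it has an off-diagonal block of rank at most one. At zero energy the scattering matrix is an object of complex analysis. In \S\ref{harm.sec} we use this to classify such blocks, and to show that the diagonal similarity is a rotation of each funnel. This gives the conformal structure. Finally, in \S\ref{unique.sec}, one derivative in the energy gives the area form.

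Several of the ingredients have precedents. Determinants with a coupling constant describe the sheets of the resolvent in even-dimensional Euclidean scattering \cite{CH:2010}. Uniqueness theorems of Carlson type, applied in the angular momentum, are a standard tool in inverse scattering \cite{DKN:2015}. The recovery of a surface from its holomorphic functions is the basis of Belishev's approach to the Calder\'on problem \cite{Be:2003}, and the sections used in \S\ref{harm.sec} are discrete Baker--Akhiezer functions in the sense of Krichever \cite{Kr:1978}.

\section{Model problems and a boundary determinant}\label{model.sec}

Throughout the paper $X$ has at least one funnel, and the holonomy of $L$ around each cusp is nontrivial. A funnel end of width $\ell$ is the cylinder $[y_0,\pi/2)\times\bbR/\ell\bbZ$ with the metric
$$
(dy^2+dt^2)/\cos^2y .
$$
We take the same $y_0\in(0,\pi/2)$ for all funnels of the surfaces being compared, and we orient $t$ so that $t+iy$ is holomorphic. Let $Z$ be the complement of the regions $y>y_0$, and let $\Sigma=\partial Z$. The cusps belong to $Z$. By the assumption on holonomy, the inclusion $H^1(Z;L)\subset L^2(Z;L)$ is compact.

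Put $\lambda=s(1-s)$. The resolvent is continued as in \cite{GZ:1995,DFP:1}, and the multiplicity of $\zeta\ne1/2$ is
$$
m_\zeta=\rank\oint_\zeta(2s-1)R(s)\,ds .
$$
Only resonances with $\re\zeta\neq1/2$ will be used.

In a flat unit frame on the $j$th funnel, sections satisfy $u(t+\ell_j)=e^{2\pi i\theta_j}u(t)$, with $0\le\theta_j<1$. We index the Fourier modes by $I=\{1,\dots,n_F\}\times\bbZ$ and set
$$
\mu_a=2\pi(k+\theta_j)/\ell_j,\qquad a=(j,k)\in I .
$$
The basis $\ell_j^{-1/2}e^{i\mu_at}$ identifies $L^2(\Sigma,dt)$ with $\ell^2(I)$. Functions of $\mu$ are regarded as diagonal matrices. In each mode, $\Delta u=\lambda u$ becomes
\begin{equation}\label{ode}
v''=(\mu^2-\lambda\sec^2y)\,v .
\end{equation}
Let $v_\pm=v_\pm(s)$ be the solutions with $v_\pm|_{y=0}=1$ and $v_\pm'|_{y=0}=\pm w$, where
$$
w=2\,\frac{\Gamma(\frac{s+1+i\mu}2)\Gamma(\frac{s+1-i\mu}2)}{\Gamma(\frac{s+i\mu}2)\Gamma(\frac{s-i\mu}2)} .
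$$
They depend only on $|\mu|$. In estimates and operator formulas, solutions and their derivatives are evaluated at $y_0$. We write $\jb{s}=1+|s|$ and
$$
M=1/\cosh\pi\mu,\qquad c=M\cos\pi s .
$$

\begin{lemma}\label{funnel.lem}
\begin{enumerate}
\item For $\re s>1/2$, the solution $v_-$ is square integrable on the funnel and does not vanish at $y_0$.
\item $v_\mp(1-s)=(1-c)^{-1}\bigl(v_\mp(s)-c\,v_\pm(s)\bigr)$.
\item As $|\mu|\to\infty$ we have $v_\pm\sim e^{\pm|\mu|y_0}$ and $v_\pm'/v_\pm\sim\pm|\mu|$, locally uniformly in $\re s>0$.
\item For $\re s\ge1/2$,
$$
|w|^{\pm1}\le C(\jb s\jb\mu)^C,\qquad |v_+|+|v_+'|\le C(\jb s\jb\mu)^Ce^{|\mu|y_0+C\re s}.
$$
\end{enumerate}
\end{lemma}
\noindent
These facts are proved in Appendix \ref{sp.sec}.

Let $\Lambda(\lambda):u|_\Sigma\mapsto\partial_yu|_\Sigma$ be the Dirichlet-to-Neumann map of $\Delta-\lambda$ on $Z$. It is meromorphic with poles of finite rank, and its principal part is $|\mu|$. Set
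$$
N(s)=-v_-'/v_-,\qquad G(s)=(\Lambda(\lambda)+N(s))^{-1}.
$$
For $\re s>1/2$, the kernel of $G(s)$ is the restriction to $\Sigma\times\Sigma$ of the kernel of $R(s)$. By Lemma \ref{funnel.lem}(3) and the analytic Fredholm theorem, $G$ is meromorphic in $\re s>0$.

For a family $v=(v_a)$ of solutions of (\ref{ode}), put $B(v)=(\Lambda v-v')v_-^{-1}$. Since $v_+'+Nv_+=2w/v_-$, we have
\begin{equation}\label{J.def}
GB(v_-)=1,\qquad GB(v_+)=J:=\frac{v_+}{v_-}-G\,\frac{2w}{v_-^2}.
\end{equation}
The operator $J$ need not be bounded, but $JM$ is of trace class because $2y_0<\pi$.

\begin{lemma}\label{J.lem}
Let $\delta(s)$ be the smaller of $1$ and the distance from $\lambda$ to $\operatorname{spec}\Delta\cup[1/4,\infty)$. There is $\varepsilon>0$ such that, for $\re s>1/2$,
$$
\|J(s)Me^{\varepsilon|\mu|}\|\le C(\jb s/\delta(s))^Ce^{C\re s}.
$$
\end{lemma}

\begin{proof}
The spectral theorem bounds $R(s):H^{-1}\to H^1$ by $C\jb s^2/\delta$. By the trace theorem the same bound holds for $G$. Let $\Delta_\mu\ge1/4$ be the Dirichlet Laplacian of a single mode on $y\ge y_0$, and let $\chi$ be a cutoff equal to $1$ near $y_0$. The square integrable solution with value $1$ at $y_0$ is $\chi-(\Delta_\mu-\lambda)^{-1}(\Delta-\lambda)\chi$. Hence $|N|\le C(\jb s\jb\mu/\delta)^C$ in each mode. Now substitute $1/v_-=(v_+'+Nv_+)/2w$ in (\ref{J.def}) and use Lemma \ref{funnel.lem}(4).
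\end{proof}

For a polynomial $P(x)$ with $P(0)=1$, even part $P_0$ and odd part $P_1$, define
$$
D(s,P)=\det\bigl(P_0(M)+J(s)P_1(M)\bigr)=\det\Bigl(GB\bigl(P_0(M)v_-+P_1(M)v_+\bigr)\Bigr).
$$
This is meromorphic in $\re s>0$. The case related to resonances is
$$
\Theta(s)=D(s,1-x\cos\pi s)=\det\bigl(1-\cos(\pi s)J(s)M\bigr).
$$
For real $s$ the matrix $G(s)$ is Hermitian, so $\Theta(s)$ is real.

\begin{proposition}\label{fe.prop}
For $0<\re s<1$,
\begin{equation}\label{fe}
D(1-s,P)\,\Theta(s)=D\bigl(s,(1-x\cos\pi s)P\bigr).
\end{equation}
In particular $\Theta$ extends meromorphically to $\bbC$, and
\begin{equation}\label{fe0}
\Theta(s)\Theta(1-s)=\prod_{a\in I}\Bigl(1-\frac{\cos^2\pi s}{\cosh^2\pi\mu_a}\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
The substitution $s\mapsto1-s$ fixes $\Lambda$. By Lemma \ref{funnel.lem}(2), it turns the operator in the definition of $D$ into
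$$
Y^{-1}B(v_--cv_+)^{-1}B\bigl((P_0-cP_1)v_-+(P_1-cP_0)v_+\bigr)Y .
$$
Here $P_i=P_i(M)$, and $Y=v_-/(v_--cv_+)$ is bounded and invertible for $s$ outside a discrete set. The two coefficients are the even and odd parts of $(1-x\cos\pi s)P$ at $x=M$. This gives (\ref{fe}). For (\ref{fe0}), take $P=1+x\cos\pi s$.
\end{proof}

\begin{proposition}\label{div.prop}
If $\re\zeta>1/2$, then $\ord_\zeta\Theta=m_{1-\zeta}-m_\zeta$.
\end{proposition}

\begin{proof}
For $v=v_-$ and $v=v_--cv_+$ consider
$$
\mathcal P_v(u,x)=\bigl((\Delta-\lambda)u,\ u|_\Sigma-vv_-^{-1}x,\ \partial_yu|_\Sigma-v'v_-^{-1}x\bigr).
$$
Here $x\in H^{3/2}(\Sigma)$, and $u\in H^1(Z)$ is $H^2$ near $\Sigma$ with $\Delta u\in L^2$. The target is $L^2(Z)\oplus H^{3/2}(\Sigma)\oplus H^{1/2}(\Sigma)$. Both families are holomorphic and Fredholm in $\re s>1/2$, and they differ by a trace class operator. Eliminating $u$ shows that $\Theta=\det(\mathcal P_{v_-}^{-1}\mathcal P_{v_--cv_+})$. By the theorem of Gohberg and Sigal \cite{GS:1971}, $\ord_\zeta\Theta$ is the polar multiplicity of $\mathcal P_{v_--cv_+}^{-1}$ minus that of $\mathcal P_{v_-}^{-1}$. (The polar multiplicity is the rank of the block Hankel matrix of singular Laurent coefficients.)

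If $h$ is supported in $Z$, then the funnel modes of $R(s)h$ are multiples of $v_-(s)$. By continuation, those of $R(1-s)h$ are multiples of $v_--cv_+$. So in the two cases the corner $h\mapsto u$ of $\mathcal P_v^{-1}$ is the restriction to $Z$ of $R(s)$ or of $R(1-s)$. The full inverse is obtained from this corner by composing with, and adding, holomorphic operators: boundary data are removed by subtracting a section with those Cauchy data, and $x$ is recovered from the Cauchy data of $u$ by taking the Wronskian with $v_+$ in finitely many modes and using the Dirichlet data in the rest. Thus the inverse and its corner have the same polar multiplicity.

Finally, let $\Pi$ be the residue of the resolvent in the variable $\lambda$ at a pole $\lambda_0$. The singular coefficients are $(\Delta-\lambda_0)^j\Pi=\Pi(\Delta-\lambda_0)^j$, so the polar multiplicity is $\rank\Pi$. By unique continuation, restriction to $Z$ does not lower this rank.
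\end{proof}

\section{Resonances and principal minors}\label{minors.sec}

From now on a prime refers to a second pair $(X',L')$. Our aim in this section is the following.

\begin{theorem}\label{minors.thm}
Suppose that $(X,L)$ and $(X',L')$ have the same resonances. Then the multisets $\{|\mu_a|\}$ and $\{|\mu_a'|\}$ agree, and
$$
\det\bigl(1+G(s)\,T(|\mu|)\bigr)=\det\bigl(1+G'(s)\,T(|\mu'|)\bigr)
$$
for every finitely supported function $T$.
\end{theorem}

We will use Carlson's theorem in this form: a function which is holomorphic in $\re s\ge3/2$, is bounded there by $C\jb s^Ce^{C\re s}$, and vanishes on $3/2+\bbN_0$, is identically zero.

\begin{lemma}\label{theta.lem}
Under the hypothesis of Theorem \ref{minors.thm}, the two multisets agree and $\Theta=\Theta'$.
\end{lemma}

\begin{proof}
The entire function
$$
Q(s)=\prod_{j=1}^{n_F}\prod_{k\ge0}\prod_\pm\bigl(1-e^{\pm2\pi i\theta_j}e^{-(s+k)\ell_j}\bigr)
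$$
has finite order, and its zeros are $-k\pm i\mu_a$. So the product (\ref{fe0}) is $Q(s)Q(1-s)$ times the exponential of a polynomial. Put $h=\Theta Q'/(\Theta'Q)$. Then $h(s)h(1-s)$ is the exponential of a polynomial, and $h$ is real on $\bbR$. By Proposition \ref{div.prop}, $h$ has no zeros or poles in $\re s>1/2$. The two symmetries show that it has none anywhere. Thus $h=e^p$ with $p$ entire, and $p(s)+p(1-s)$ is a polynomial.

We claim that $p$ is a polynomial. Put $\nu=s-1/2$, and map $\re\nu>0$ to the unit disc by $\omega=(\nu-1)/(\nu+1)$. By Lemma \ref{J.lem} the singular values of $JM$ decay exponentially, and
$$
\log|\Theta(s)|\le C\bigl(\jb s+\log(1/\delta(s))\bigr)^2 .
$$
The distance from $\lambda$ to $[1/4,\infty)$ is at least $(\re\nu)^2$, and $\Delta$ has finitely many eigenvalues below $1/4$. After multiplication by a polynomial which removes their poles, $\Theta$ and $\Theta'$ are therefore bounded by $\exp C(1-|\omega|)^{-2}$. By Jensen's formula the mean of $|\re p|$ on $|\omega|=r$ is $O((1-r)^{-2})$. By the Schwarz formula $|p|\le C(1-|\omega|)^{-3}$. Using the symmetry of $p$, we get $|p|\le C\jb s^C|\re\nu|^{-3}$ in the whole plane. The claim follows from the maximum principle, applied to $(\nu^2+r^2)^3p$ on $|\nu|\le r$.

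On $3/2+\bbN_0$ we have $\Theta=\Theta'=1$. Hence $h=Q'/Q$ on this sequence, where it is positive and tends to $1$. We may take $p$ real on $\bbR$, and then $p=0$. So $Q=Q'$ on $3/2+\bbN_0$, and by Carlson's theorem $Q=Q'$ everywhere. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minors.thm}]
We show by induction on $m$ that $D(s,P)=D'(s,P)$ for $P=\prod_{i=1}^m(1-z_ix)$ and all $z_i\in\bbC$. For $m=0$ both sides equal $1$. Assume the statement for $m$, and let $F(s;z_1,\dots,z_{m+1})$ be the difference of the two sides for $m+1$. By (\ref{fe}) and Lemma \ref{theta.lem},
$$
F(s;z_1,\dots,z_m,\cos\pi s)=0 .
$$
Taking the coefficient of any monomial in $z_1,\dots,z_m$ gives a locally uniformly convergent identity
$$
\sum_{k\ge0}F_k(s)\cos^k\pi s=0,\qquad \re s\ge3/2,
$$
where the $F_k$ are Taylor coefficients of $F$. Each $F_k$ is a polynomial in traces of products of $M$ and $JM$, and of their primed versions. So it satisfies the bound in Carlson's theorem, by Lemma \ref{J.lem}. The identity shows that $F_0$ vanishes on $3/2+\bbN_0$, and hence $F_0=0$. Dividing by $\cos\pi s$ and repeating, we find that every $F_k$ vanishes. This completes the induction.

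In particular $\det(1+JP_1(M))=\det(1+J'P_1(M'))$ for every odd polynomial $P_1$. The eigenvalues of $M$ are positive, determine $|\mu|$, and accumulate only at $0$. By the Weierstrass theorem, $M^{-1}T(|\mu|)$ is a norm limit of operators $M^{-1}P_1(M)$. Hence $\det(1+JT)=\det(1+J'T)$. For small $T$, (\ref{J.def}) gives
$$
1+JT=\Bigl(1-G\,\frac{2wT}{v_-^2+v_-v_+T}\Bigr)\Bigl(1+\frac{v_+}{v_-}T\Bigr).
$$
The multiplier of $G$ ranges over all small functions with a given finite support. Since $\det(1+GT)$ is a polynomial in the values of $T$, the theorem follows.
\end{proof}

\section{Harmonic sections and Fourier multipliers}\label{harm.sec}

In this section all pairs satisfy the hypothesis
\begin{itemize}
\item[(H)] $n_F\ge3$, the numbers $|\mu_a|$ are distinct, and either $X$ has genus zero or $\kappa$ is injective.
\end{itemize}
In particular $\theta_j\ne0,1/2$, and no $\mu_a$ vanishes. Since $N(1)=\mu\coth(\mu(\pi/2-y_0))$, the matrix $S=|\mu|-N(1)$ is of trace class. For $s$ near $1$ define
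\begin{equation}\label{A.def}
H(s)=(\Lambda(\lambda)+N(s)+S)^{-1},\qquad A(s)=2|\mu|^{1/2}H(s)|\mu|^{1/2}-1 .
\end{equation}
The inverse exists because $\Lambda(0)\ge0$. For real $s$ the matrix $A(s)$ is Hermitian.

The matrix $A=A(1)$ has a conformal meaning. Attach half-infinite flat cylinders $y\ge y_0$ to $Z$. The result is a compact Riemann surface $\hX$ with finitely many points removed. These are the \emph{funnel points} $p_1,\dots,p_{n_F}$ and the \emph{cusp points}. At a cusp point, a harmonic section has finite energy if and only if it is bounded, and it then tends to zero. We always impose this condition. On the cylinders, the $a$th Fourier coefficient of a harmonic section is
$$
|\mu_a|^{-1/2}\bigl(x_ae^{|\mu_a|(y-y_0)}+\xi_ae^{-|\mu_a|(y-y_0)}\bigr).
$$
For each finitely supported vector $x$ there is exactly one harmonic section with \emph{growing amplitudes} $x$. It satisfies
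\begin{equation}\label{ampl}
u|_\Sigma=2H(1)|\mu|^{1/2}x,\qquad \xi=Ax .
\end{equation}

Let $W$ be the space of those sections of this kind which are holomorphic. Equivalently, $x_a=0$ for $\mu_a>0$ and $\xi_a=0$ for $\mu_a<0$. A harmonic section which is holomorphic, or antiholomorphic, on an open set is so everywhere. In the coordinate $z=\exp\bigl(2\pi i(t+i(y-y_0))/\ell_j\bigr)$ at $p_j$, an element of $W$ has an expansion
\begin{equation}\label{laurent}
f=z^{\theta_j}\sum_kf_{j,k}z^k .
\end{equation}
The locally bounded holomorphic sections of $L$ define a holomorphic line bundle $\widehat L$ on $\hX$. The space $W$ consists of its meromorphic sections with poles only at funnel points.

A diagonal matrix $U=(u_{j,k})$ acts on the collection of expansions (\ref{laurent}). We write $Uf\in W'$ if the results are the expansions of an element of $W'$.

\begin{proposition}\label{mult.prop}
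\begin{enumerate}
\item Suppose that $(X,L)$ and $(X',L')$ have the same $\ell_j$ and $\theta_j$. If $U$ has nonzero entries and $UW=W'$, then $u_{j,k}=c_j\eta_j^k$ for some constants $c_j,\eta_j$.
\item If the entries of $U$ are $0$ or $1$, and $U$ maps a subspace $W_0\subset W$ of finite codimension into $W$, then $U$ or $1-U$ has finite rank.
\end{enumerate}
\end{proposition}

The proof rests on two lemmas. In both we work at $p_1$, write $u_k=u_{1,k}$, and identify a section with the Laurent series $\sum f_{1,k}z^k$. Let $\phi=\exp\int_{p_1}\omega$, where $\omega$ is the differential on $\hX$ with simple poles of residues $1$ and $-1$ at $p_2$ and $p_3$, and with imaginary periods. Then $\phi$ is a meromorphic section of a flat unitary line bundle $\chi_0$ on $\hX$, with divisor $p_2-p_3$. Near $p_1$,
$$
\phi=1+bz^d+O(z^{d+1}),\qquad b\ne0 .
$$
In genus zero $\phi$ is a global coordinate, so $d=1$.

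\begin{lemma}\label{scale.lem}
In case (1), $u_k=\sum_{i=1}^dc_i\eta_i^k$ for all $k$, with distinct nonzero $\eta_i$. In case (2) the same holds for all but finitely many $k$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the genus. Fix $r\in\bbZ$ and a large integer $e$, independent of $r$, and put $\rho=\deg\widehat L+e$. For a flat unitary line bundle $\chi$ on $\hX$, trivialized near $p_1$, let
$$
B_\chi=H^0\bigl(\hX,\widehat L(-rp_1+(r+e)p_3)\otimes\chi\bigr).
$$
These spaces all have dimension $\rho+1-\gamma$, so they vary continuously over the compact torus of such $\chi$. A nonzero element $\sum\beta_kz^k$ has order between $r$ and $r+\rho$. By compactness,
\begin{equation}\label{jet}
|\beta_k|\le C_k\max_{r\le i\le r+\rho}|\beta_i|,
\end{equation}
uniformly in $\chi$. For $m\in\bbN$ put
$$
V_m=\phi^mB_{\chi_0^{-m}}=H^0\bigl(\hX,\widehat L(-rp_1-mp_2+(m+r+e)p_3)\bigr)\subset W .
$$
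This subspace is defined by lower bounds for the orders at the funnel points. So $UV_m=V_m'$ in case (1), and $U(V_m\cap W_0)\subset V_m$ in case (2).

Now substitute $z=m^{-1/d}\zeta$ and let $m\to\infty$. The substitution commutes with $U$, and limits are taken coefficient by coefficient. We have $\phi^{\pm m}\to e^{\pm b\zeta^d}$. Let $\mathcal P$ be the span of $\zeta^r,\dots,\zeta^{r+\rho}$. By (\ref{jet}), if the first $\rho+1$ rescaled coefficients of elements of $B_{\chi_0^{-m}}$ stay bounded, then the others tend to zero. Thus every limit of elements of $V_m$ lies in $e^{b\zeta^d}\mathcal P$. Moreover, subspaces of $V_m$ of a fixed dimension converge, along a subsequence, to a subspace of the same dimension. To see this, use bases which are orthonormal for those $\rho+1$ coefficients.

\emph{Case (2).} We obtain a subspace $\mathcal P_0\subset\mathcal P$, of codimension at most $\gamma+\operatorname{codim}W_0$, with $U(e^{b\zeta^d}\mathcal P_0)\subset e^{b\zeta^d}\mathcal P$. Let $r\le k<r+d$. Since $e$ is large, $\mathcal P_0$ contains a nonzero element $\zeta^kp(\zeta^d)$. The coefficient of $\zeta^{k+id}$ in $\zeta^kp(\zeta^d)e^{b\zeta^d}$ is $q(i)b^i/i!$, where $q$ is a nonzero polynomial of the same degree as $p$. The image under $U$ has the same form, so
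$$
u_{k+id}\,q(i)=\tilde q(i),\qquad i\ge0,
$$
for a polynomial $\tilde q$. Then $\tilde q(\tilde q-q)=0$, so $\tilde q$ is $0$ or $q$. Thus $u_{k+id}$ is constant in $i\ge0$, with at most $\rho$ exceptions. Letting $r\to-\infty$, we see that $(u_k)$ agrees with a sequence of period $d$ outside a finite set.

\emph{Case (1).} By symmetry we may first suppose that $d\le d'$. Let $b'$ be the coefficient of $z^d$ in $\phi'$. The closure of $\{(\chi_0^{-m},\chi_0'^{-m})\}$ is a compact group, and each of its points is a limit with $m\to\infty$. By semicontinuity of ranks, it has a nonempty open subset on which the sets of orders occurring in $B_\chi$ and in $B'_{\chi'}$ are constant. We pass to a subsequence converging to a point of this subset. Since $UV_m=V_m'$, the two sets of orders are equal. Call this set $\Omega$.

The reduced echelon bases of $B_\chi$ and $B'_{\chi'}$ converge along the subsequence. Hence the rescaled spaces $V_m$ and $V'_m$ tend to the spans of $\zeta^ke^{b\zeta^d}$ and of $\zeta^ke^{b'\zeta^d}$, $k\in\Omega$, and $U$ maps the first span into the second. As $\Omega$ omits only $\gamma$ integers of $[r,r+\rho]$, it meets every residue class modulo $d$. If $k$ is its largest element in a class, then comparison of supports gives
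$$
U(\zeta^ke^{b\zeta^d})=u_k\zeta^ke^{b'\zeta^d}.
$$
Therefore $b'\ne0$, so $d=d'$, and $u_{k+d}=(b'/b)u_k$ for all $k\ge r+\rho$. Now let $r\to-\infty$.
\end{proof}

\begin{lemma}\label{rot.lem}
Let $\kappa$ be injective and let $X$ have positive genus. Let $\eta_1,\dots,\eta_m$ be distinct and nonzero, and let $c_1,\dots,c_m$ be nonzero. Suppose that for all $f$ in a subspace of finite codimension in $W$, the series $\sum_ic_if(\eta_iz)$ is the expansion at $p_1'$ of an element of $W'$. Then $m\le1$.
\end{lemma}

\begin{proof}
Regard the function fields $K$ and $K'$ of $\hX$ and $\hX'$ as subfields of $\bbC((z))$, and let $\mathbb F$ be an algebraic closure of $\bbC((z))$. Let $\mathcal O\subset K$ be the ring of functions with poles only at funnel points. Fix nonzero $\psi\in W$ and $\psi'\in W'$. Put $\sigma_i(a)=a(\eta_iz)$ and $g_i=c_i\psi(\eta_iz)/\psi'(z)$. The $\sigma_i$ are distinct embeddings of $K$, and $\sum g_i\sigma_i(a)\in K'$ for all $a$ in a subspace of finite codimension in $\mathcal O$.

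We use a variant of Dedekind's lemma: a nontrivial combination $\Phi=\sum h_i\tau_i$ of distinct $\bbC$-embeddings $K\to\mathbb F$, with $h_i\in\mathbb F$, cannot map $\mathcal O$ into a space of finite dimension over $\bbC$. This is clear for one term. For more terms, $a\mapsto\Phi(a_0a)-\tau_1(a_0)\Phi(a)$ would be a shorter combination with the same property, and it is nontrivial for a suitable $a_0\in\mathcal O$.

For an automorphism $\tau$ of $\mathbb F$ over $K'$, apply this to $\sum g_i\sigma_i-\sum\tau(g_i)\tau\sigma_i$. It follows that $\tau$ permutes the pairs $(g_i,\sigma_i)$. Hence $g_i$ and $\sigma_i(K)$ are algebraic over $K'$.

Suppose that $m\ge2$. Then $\sigma_1(K)$, $\sigma_2(K)$ and $g_1/g_2$ generate the function field of a compact Riemann surface $Y$. We obtain distinct nonconstant maps $\pi_1,\pi_2:Y\to\hX$ with
$$
\pi_1^*\,d\log\psi-\pi_2^*\,d\log\psi=d\log(g_1/g_2).
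$$
Here $d\log\psi$ is computed in a flat frame. It is a meromorphic differential on $\hX$ whose periods exponentiate to the monodromy of $L$. If $Y^\circ$ is the complement of a large enough finite subset of $Y$, it follows that $\kappa\circ\pi_{1*}=\kappa\circ\pi_{2*}$ on $H_1(Y^\circ,\bbZ)$. Since $\kappa$ is injective,
$$
\pi_{1*}=\pi_{2*}:H_1(Y^\circ,\bbZ)\to H_1(X,\bbZ).
$$
As $X$ has at least three ends, the classes of any two ends are linearly independent. Consideration of a small loop around a point $q\in\pi_1^{-1}(p_1)$ then shows that $\pi_2(q)=p_1$. Also, the two pullbacks of any holomorphic differential on $\hX$ have the same periods, so they are equal. Thus $\pi_1$ and $\pi_2$ have the same composition with the Abel--Jacobi embedding of $\hX$. This contradicts $\pi_1\ne\pi_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mult.prop}]
The lemmas apply at every funnel point, and (1) follows at once. For (2), shrink $W_0$ so that its elements have zero coefficients at the finitely many exceptional indices of Lemma \ref{scale.lem}. Then the lemmas, with $X'=X$, give $u_{j,k}=c_j\eta_j^k$ away from those indices. This sequence is constant in $k$, and equal to $0$ or $1$. If both constants occurred, then for nonzero $f\in W_0$ the section $Uf$ would vanish near one funnel point and not near another. That is impossible.
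\end{proof}

We can now describe the off-diagonal blocks of $A$ of small rank. Write $A[\alpha|\beta]$ for the submatrix with rows $\alpha$ and columns $\beta$, and $A[\alpha]=A[\alpha|\alpha]$. A \emph{triple} will mean a three-element set $\alpha\subset I$ with $\rank A[\alpha^c|\alpha]=1$.

\begin{proposition}\label{cut.prop}
Suppose that $\emptyset\ne\alpha\ne I$ and $\rank A[\alpha^c|\alpha]\le1$. Then the rank is $1$, and either $\alpha$ or $\alpha^c$ is a singleton or a triple. Triples occur only if $n_F=3$, and have the following properties.
\begin{enumerate}
\item They are pairwise disjoint, and each has one index $a_j$ in each funnel $j$.
\item After renumbering the funnels, independently of the triple $\alpha$, the column $a_1$ of $A[\alpha^c|\alpha]$ is nonzero, the column $a_3$ of $A$ has support $\{a_1,a_2\}$, and
\begin{equation}\label{balance}
\ell_1|\mu_{a_1}|+\ell_2|\mu_{a_2}|=\ell_3|\mu_{a_3}| .
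\end{equation}
\item For $b\notin\alpha$, the matrix $A[\alpha\cup\{b\}]$ becomes real after conjugation by a unitary diagonal matrix.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U$ be the coordinate projection onto $\alpha$. Then $UA-AU$ has finite rank. If the growing amplitudes of $f\in W$ lie in its kernel, then $Uf\in W$ by (\ref{ampl}). By Proposition \ref{mult.prop}(2), we may assume that $\alpha$ is finite.

Let $\mathcal H_\alpha$ be the space of harmonic sections for which both $x$ and $\xi$ are supported in $\alpha$. Such a section is determined by its amplitudes in any one funnel. Hence
$$
|\alpha|-\rank A[\alpha^c|\alpha]=\dim\mathcal H_\alpha\le2\lfloor|\alpha|/n_F\rfloor .
$$
So the rank is $1$, and either $|\alpha|=1$ or $|\alpha|=n_F=3$.

In the second case $\dim\mathcal H_\alpha=2$, and $\alpha$ has one index $a_j$ in each funnel. Put $\nu_j=\ell_j\mu_{a_j}/2\pi$. There are $\psi,\psi^*\in\mathcal H_\alpha$ equal to $z^{\nu_1}$ and $\bar z^{-\nu_1}$ near $p_1$. The first is holomorphic, so it is a multiple of $z^{\nu_j}$ near each $p_j$. The second is antiholomorphic. Their pointwise Hermitian product is holomorphic and equals $1$ near $p_1$, so $\psi^*=\psi/|\psi|^2$. Thus $\psi$ has no zeros, there are no cusps, and $\nu_1+\nu_2+\nu_3=0$.

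Two triples which share an index have proportional sections $\psi$, so they coincide. For any two triples the differentials $d\log\psi$ are proportional near $p_1$, so the vectors $(\nu_j)$ are proportional. We may therefore number the funnels so that $\nu_3$ always has the sign opposite to that of $\nu_1$ and $\nu_2$. This gives (\ref{balance}). The growing amplitudes of $\psi$ and $\psi^*$ span the kernel of $A[\alpha^c|\alpha]$, and their supports are $\{a_3\}$ and $\{a_1,a_2\}$ in some order. The decaying amplitudes have the complementary supports. This proves (1) and (2).

Change the phases of the three basis vectors so that the nonzero amplitudes of $\psi$ are positive. Then so are those of $\psi^*$. The kernel of $A[\alpha^c|\alpha]$ is now spanned by two real vectors, so the rows of this matrix are multiples of one real vector. Also $A[\alpha]$ maps the two real vectors to real vectors. Its imaginary part is thus a real skew-symmetric matrix of rank at most one, and so it vanishes. A change of phase at $b$ gives (3).
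\end{proof}

Let $I^*$ be obtained from $I$ by deleting the indices $a_2,a_3$ of every triple. It contains all the indices of the first funnel. A partition of $I^*$ extends to a partition of $I$ which splits no triple. By Proposition \ref{cut.prop}(2), this extension does not change the rank of the off-diagonal block. Consequently
\begin{equation}\label{nocut}
\rank A[\alpha|\beta]\ge\min(2,|\alpha|,|\beta|)\qquad\text{whenever } I^*=\alpha\sqcup\beta .
\end{equation}

\section{Isoresonant uniqueness for surfaces with hyperbolic ends}\label{unique.sec}

Theorems \ref{thm.main} and \ref{thm.three} will both be deduced from the following statement.

\begin{theorem}\label{thm.tech}
Let $(X,L)$ and $(X',L')$ satisfy (H), with $n_F'=n_F$, $\ell_j'=\ell_j$ and $\theta_j'\equiv\pm\theta_j$ modulo $1$. Identify $I$ and $I'$ by means of $|\mu|$. If $G(s)$ and $G'(s)$ have the same finite principal minors for $s$ near $1$, then there is an isometry $X\to X'$ which carries $L$ to $L'$ or to its conjugate.
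\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Since $\kappa$ is injective and there are at least three ends, the numbers $1,\theta_i,\theta_j$ are linearly independent over $\bbQ$ for $i\ne j$. Together with (\ref{adm}), this gives (H). It also shows that the $2n_F$ progressions $\pm2\pi(\bbZ+\theta_j)/\ell_j$ span distinct affine $\bbQ$-lines in $\bbR$. Two such lines share at most one point. So these are exactly the lines which meet the set $\{\pm\mu_a\}$ in infinitely many points, and each intersection is the corresponding progression up to a finite set.

The set $\{\pm\mu_a\}$ therefore determines $n_F$, the $\ell_j$, and the $\theta_j$ up to sign. By Theorem \ref{minors.thm} this set is the same for both pairs. Since the $|\mu_a|$ are distinct, the same theorem shows that $G(s)$ and $G'(s)$ have the same principal minors. Now apply Theorem \ref{thm.tech}.
\end{proof}

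\begin{proof}[Proof of Theorem \ref{thm.three}]
By Theorem \ref{minors.thm}, applied to the trivial bundles, the two surfaces have the same widths $\ell_j$. Let $Y$ be the quotient of $X$ by the isometry of order three, and let $L$ be the flat bundle on $Y$ given by a nontrivial character of the deck group. The isometry rotates the $j$th funnel by $\pm\ell_j/3$. So the funnels of $Y$ have widths $\ell_j/3$, and $\theta_j\in\{1/3,2/3\}$. The numbers $|\mu_a|$ for $(Y,L)$ are $2\pi k/\ell_j$ with $k>0$ and $3\nmid k$, each occurring once. Thus $(Y,L)$ satisfies (H).

If $T$ is supported on these numbers, then decomposition under the deck group gives
$$
\det(1+G_XT)=\det(1+G_{Y,L}T)\det(1+G_{Y,\bar L}T)=\det(1+G_{Y,L}T)^2,
$$
because $G_{Y,\bar L}$ is the transpose of $G_{Y,L}$. The square root is fixed by its value at $T=0$. Hence Theorem \ref{thm.tech} applies to $(Y,L)$ and $(Y',L')$. The resulting isometry preserves the kernel of the holonomy, so it lifts to an isometry $X\to X'$.
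\end{proof}

To prove Theorem \ref{thm.tech} we need a version of Loewy's theorem for infinite matrices.

\begin{lemma}\label{loewy.lem}
Let $A(s)$ and $A'(s)$ be Hermitian matrices indexed by a countably infinite set $I^*$, with entries real analytic on an interval around $s=1$. Suppose that they have the same finite principal minors, and that $A(1)$ satisfies (\ref{nocut}). Then, possibly after transposing $A'(s)$ for all $s$, there are real analytic germs $u_a(s)$ at $s=1$, of modulus one, such that
\begin{equation}\label{gauge}
A'_{ab}(s)=u_a(s)A_{ab}(s)u_b(s)^{-1},\qquad a,b\in I^*.
\end{equation}
\end{lemma}
\noindent
The proof is given at the end of this section.

\begin{proof}[Proof of Theorem \ref{thm.tech}]
By continuity, $\det(1+GT)=\det(1+G'T)$ for every diagonal $T$ of trace class. Since
$$
\det(1+HT)=\det(1+G(S+T))/\det(1+GS),
$$
the matrices $A(s)$ and $A'(s)$ of (\ref{A.def}) have the same principal minors. Replacing $L'$ by its conjugate transposes $A'(s)$. So by Lemma \ref{loewy.lem} we may assume (\ref{gauge}).

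\emph{Step 1: at $s=1$, the relation (\ref{gauge}) extends to all of $I$.} Let $\alpha=\{a_1,a_2,a_3\}$ be a triple for $A$. The minors of orders one and two give $|A'_{ab}|=|A_{ab}|$. So the column $a_3$ of $A'$ has support $\{a_1,a_2\}$. The corresponding section $\psi'$ on $X'$ is a single growing mode at $p_3'$, and a single decaying mode at each of $p_1'$ and $p_2'$. In particular it is holomorphic or antiholomorphic. By (\ref{balance}), the residues of $\partial\log|\psi'|^2$ at the funnel points sum to zero. Its residues at zeros and cusp points would be positive, so there are no such points. Hence $\psi'/|\psi'|^2$ is a second element of $\mathcal H'_\alpha$, and $\alpha$ is a triple for $A'$.

Choose $b\in I^*\setminus\alpha$ with $A_{ba_1}\ne0$. The matrices $A[\alpha\cup\{b\}]$ and $A'[\alpha\cup\{b\}]$ are irreducible. By Proposition \ref{cut.prop}(3), each is diagonally similar to a symmetric matrix. Irreducible symmetric matrices with the same principal minors are diagonally similar \cite{ES:1980}. So our two matrices are diagonally similar, and since they are Hermitian the similarity can be taken unitary. Normalize it to equal $u_b$ at $b$. It then equals $u_{a_1}$ at $a_1$, and we use it to define $u_{a_2}$ and $u_{a_3}$. For $a\in\alpha$ and $i\notin\alpha$ we have
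$$
A_{ia}=A_{ia_1}A_{ba}/A_{ba_1},
$$
and likewise for $A'$. These identities and their conjugates, for all triples, give
$$
A'=UAU^{-1}\quad\text{on } I,\qquad U=(u_a(1)).
$$

\emph{Step 2: the conformal structure.} On each funnel either $\mu'=\mu$ or $\mu'=-\mu$. Reversing the orientation of $X'$ changes all these signs and does not change $A'(s)$. So we may suppose that $\mu'=\mu$ on the first funnel. Let $f\in W$ be nonzero, with amplitudes $(x,\xi)$. The section on $X'$ with amplitudes $(Ux,U\xi)$ is holomorphic near $p_1'$, and hence everywhere. If $\mu'=-\mu$ on some funnel, this section would also be antiholomorphic. It would then be parallel, which is impossible as $\theta_1'\ne0$. Thus $\theta_j'=\theta_j$ for all $j$, and $UW=W'$.

By Proposition \ref{mult.prop}(1), $u_{j,k}=c_j\eta_j^k$, where now $|c_j|=|\eta_j|=1$. After changing the origin of $t$ and the flat frame in each funnel of $X'$, we have $U=1$. So the elements of $W$ and $W'$ have the same expansions at the funnel points.

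Ratios of elements of $W$ form the function field of $\hX$. We therefore get a biholomorphism $\hX\to\hX'$ which takes $p_j$ to $p_j'$ and is the identity in the coordinates $z$. For corresponding nonzero $\psi\in W$ and $\psi'\in W'$, it carries $d\log\psi$ to $d\log\psi'$. The cusp points are the poles of this differential with non-integral residue, other than the $p_j$. So the cusp points correspond. The rule $\psi\mapsto\psi'$ defines a flat isomorphism $L\to L'$, which is the identity in the frames on the funnels.

We may thus regard $X$ and $X'$ as one surface, with one flat bundle and two conformal metrics $g$ and $g'$ which agree outside $Z$.

\emph{Step 3: the area form.} Let $\sigma=dg'-dg$ be the difference of the area measures. It is a finite signed measure on $Z$. For harmonic sections $f_1,f_2$, Green's formula gives
$$
\bigl\langle\partial_\lambda\Lambda(0)f_1|_\Sigma,f_2|_\Sigma\bigr\rangle=-\int_Zf_1\bar f_2\,dg .
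$$
Let $x^1,x^2$ be their growing amplitudes, and let a dot denote $\partial_\lambda$ at $s=1$. Since $N(s)+S$ is the same for both metrics, (\ref{A.def}) and (\ref{ampl}) give
$$
\langle(\dot A'-\dot A)x^1,x^2\rangle=\frac12\int_Zf_1\bar f_2\,\sigma .
$$
Suppose now that $f_1,f_2\in W$ have poles only at $p_1$. Then $x^1$ and $x^2$ are supported in $I^*$. By (\ref{gauge}), the left-hand side is the finite sum
$$
\sum_a\dot u_a\Bigl((Ax^1)_a\,\overline{x^2_a}-x^1_a\,\overline{(Ax^2)_a}\Bigr).
$$
Every term vanishes, because $x^i$ is supported where $\mu<0$ and $Ax^i$ is supported where $\mu>0$.

Fix a nonzero $\psi\in W$ with poles only at $p_1$. We have shown that
$$
\int_Za_1\bar a_2\,|\psi|^2\sigma=0
$$
for all meromorphic functions $a_1,a_2$ on $\hX$ with poles only at $p_1$. These functions form an algebra which separates the points of the closure of $Z$ in $\hX$. By the Stone--Weierstrass theorem, $|\psi|^2\sigma=0$. Hence $\sigma=0$ and $g=g'$.
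\end{proof}

\begin{proof}[Proof of Lemma \ref{loewy.lem}]
We use two results on finite matrices. The first is Loewy's theorem \cite{Lo:1986}; see also \cite{CGGR:2024}. Let $B$ be irreducible of size at least four. Suppose that for each partition of the indices into sets $\alpha,\beta$ of size at least two, one of $B[\alpha|\beta]$ and $B[\beta|\alpha]$ has rank at least two. Then every matrix with the same principal minors as $B$ is diagonally similar to $B$ or to $B^t$.

The second is the K\"onig--Egerv\'ary theorem for mixed matrices \cite[\S4.2]{Mu:2000}. Let $B$ be constant, and let the nonzero entries of $T$ be independent indeterminates. Then $\rank(B+T)$ is the minimum of $\rank B[\alpha|\beta]+|\alpha^c|+|\beta^c|$, over all sets of rows $\alpha$ and columns $\beta$ with $T[\alpha|\beta]=0$.

For disjoint finite sets $F,E\subset I^*$ and a real diagonal matrix $T$ on $E$, form the Schur complement
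$$
A^T=A[F]-A[F|E]\,(A[E]+T)^{-1}A[E|F].
$$
Its principal minors are determined by $T$ and those of $A$. For generic $T$ and $F=\alpha\sqcup\beta$, the second theorem gives
\begin{equation}\label{linking}
\rank A^T[\alpha|\beta]=\min_{E=E_1\sqcup E_2}\rank A[\alpha\cup E_1|\beta\cup E_2].
\end{equation}

Fix $F$ with $|F|\ge4$. By (\ref{nocut}), every extension of a partition $F=\alpha\sqcup\beta$ to $I^*$ has, in its off-diagonal block of $A(1)$, a nonzero minor of order $\min(2,|\alpha|,|\beta|)$. The space of partitions of $I^*$ is compact, so finitely many minors serve for all of them. Choose $E$ so that $E\cup F$ contains their indices. For all $s$ outside a countable set these minors remain nonzero, for every $F$.

Fix such an $s$. By (\ref{linking}), Loewy's theorem applies to $A^T(s)$ for generic $T$. So $A'^T(s)$ is diagonally similar to $A^T(s)$ or to its transpose. Both matrices are Hermitian and irreducible, so the similarity can be taken unitary. Let the entries of $T$ tend to infinity, and then let $F$ exhaust $I^*$. By compactness of the group of unitary diagonal matrices, $A'(s)$ is conjugate by such a matrix to $A(s)$ or to $A(s)^t$.

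One alternative holds for uncountably many $s$, and we may assume that it is the first. By (\ref{nocut}), the graph of nonzero entries of $A(1)$ is connected. Choose a rooted spanning tree, put $u_a=1$ at the root, and define $u_a/u_b=A'_{ab}/A_{ab}$ along its edges. The $u_a$ are meromorphic near the interval, analytic at $s=1$, and of modulus one for real $s$. The identity (\ref{gauge}) holds for uncountably many $s$, and therefore identically.
\end{proof}

\appendix
\section{Special function calculations}\label{sp.sec}

\begin{proof}[Proof of Lemma \ref{funnel.lem}]
On the strip $|y|<\pi/2$, the function $\cos y/(\cosh t+\sin y)$ is a Poisson kernel of the hyperbolic plane. So for $\re s>0$,
$$
V(y)=\int_\bbR e^{i\mu t}\Bigl(\frac{\cos y}{\cosh t+\sin y}\Bigr)^sdt
$$
solves (\ref{ode}), and it is $O(\cos^{\re s}y)$ as $y\to\pi/2$. The formula
$$
\int_\bbR\frac{e^{i\mu t}}{\cosh^st}\,dt=\frac{2^{s-1}}{\Gamma(s)}\,\Gamma\Bigl(\frac{s+i\mu}2\Bigr)\Gamma\Bigl(\frac{s-i\mu}2\Bigr)
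$$
gives $V'(0)=-wV(0)$. Hence $v_\mp(y)=V(\pm y)/V(0)$. For $\re s>1/2$, a zero of $v_-$ at $y_0$ would give a Dirichlet eigenvalue of the funnel end outside $[1/4,\infty)$. Hardy's inequality excludes this, and (1) follows.

The reflection formula for the Gamma function gives
$$
\frac{w(1-s)}{w(s)}=\cot\frac{\pi(s+i\mu)}2\,\cot\frac{\pi(s-i\mu)}2=\frac{1+c}{1-c}.
$$
We obtain (2) by comparing Cauchy data at $y=0$.

The singularities of the integrand of $V$ nearest to the real axis are $t=\pm i(\pi/2+y)$. Shifting the contour and applying Watson's lemma, we find that as $|\mu|\to\infty$,
$$
V(y)\sim\frac{2\pi}{\Gamma(s)}|\mu|^{s-1}e^{-|\mu|(\pi/2+y)},\qquad V'(y)\sim-|\mu|V(y),
$$
locally uniformly in $s$ and $y$. This proves (3).

The bound on $w$ in (4) is a consequence of Stirling's formula. For the bound on $v_+$, put $q=\mu^2-\lambda\sec^2y$ and $\mathcal E=|v_+'|^2+(1+|q|)|v_+|^2$. Take square roots with nonnegative real part. Since $|q+|q||=2|q|^{1/2}\re\sqrt q$, equation (\ref{ode}) gives
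$$
\frac{\mathcal E'}{\mathcal E}\le2\re\sqrt q+1+\frac{|q'|}{1+|q|}.
$$
The function $\re\sqrt q=((|q|+\re q)/2)^{1/2}$ is subadditive in $q$. As $-\lambda=(s-1/2)^2-1/4$, it follows that
$$
\re\sqrt q\le|\mu|+(\re s-1/2)\sec y .
$$
For $0\le y\le y_0$, the point $q$ moves monotonically along a segment of length $O(|\lambda|)$. So the integral of $|q'|/(1+|q|)$ is $O(\log(2+|\lambda|))$. Integration from $0$ to $y_0$ now gives (4).
\end{proof}

\end{document}
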